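\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}

\title[Global Existence for Coupled KPZ]{Global-in-Time Existence for Coupled KPZ Equations without the Trilinear Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H17, 60L30, 35A01, 35K40}

\begin{document}

\begin{abstract}
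We prove that coupled KPZ equations on the circle, driven by space-time white noise, are globally well-posed whenever their nonlinearity and viscosity dissipate a quadratic energy. The covariance of the noise is arbitrary. Earlier global results for genuinely coupled systems assume the trilinear condition, which ties this energy to the noise and makes the invariant measure Gaussian. Without it, there is neither an explicit invariant measure nor the comparison principle behind the recent scalar result of \cite{SS26}. Our theorem covers all strongly hyperbolic two-component systems with scalar viscosity, and for weak noise it produces an invariant measure. The proof expands the solution around a deterministic profile, on time windows adapted to the size of that profile, and closes an energy estimate that is critical for white noise.
\end{abstract}

\maketitle

\section{Introduction}

This article proves global-in-time well-posedness for the coupled KPZ equation
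\begin{equation}\label{eq:KPZ}
\p_t h=D\p_x^2h+B(\p_xh,\p_xh)+V\p_xh+\sigma\xi
\end{equation}
on $\R_+\times\T$, where $\T=\R/\mathbb Z$. Here $h$ takes values in $\R^d$, the map $B\colon\R^d\times\R^d\to\R^d$ is symmetric and bilinear, $D,V,\sigma$ are constant matrices, and $\xi$ is an $\R^d$-valued space-time white noise. Such systems describe drifting directed lines \cite{EK92} and are the basic equations of nonlinear fluctuating hydrodynamics \cite{Spo14}. Our only structural hypothesis involves neither $V$ nor $\sigma$.

\begin{assumption}\label{ass}
There is an inner product on $\R^d$ for which $D$ is symmetric and positive definite and the form $(e_1,e_2,e_3)\mapsto\langle B(e_1,e_2),e_3\rangle$ is totally symmetric.
\end{assumption}

It ensures that, when $V=\sigma=0$, the $L^2$ norm of the slope $\p_xh$ decreases. Some hypothesis is needed. The equation $\p_th=\p_x^2h+(\p_xh)^2$ for complex $h$ is of the form \eqref{eq:KPZ}, and it explodes when the solution $e^h$ of the heat equation acquires a zero; see \cite{PS08}.

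Solutions are understood in the usual sense. Let $\xi^N$ be obtained from $\xi$ by the spatial Fourier multiplier $\varrho(k/N)$, where $\varrho\in C_c^\infty(\R;[0,1])$ is even and $\varrho(0)=1$. Let $h^N$ solve \eqref{eq:KPZ} with noise $\xi^N$ and with the BPHZ counterterm, which is a constant vector. For initial data in $C^\theta$ with $\theta\in(0,\frac12)$, the $h^N$ converge in probability to a Markov process $h$ up to the explosion time $T_*>0$ of $\|\p_xh\|_{C^{\theta-1}}$. The limit depends continuously on the initial data and lies in $C^{\theta'}$ for every $\theta'<\frac12$ at positive times. See \cite{FH17,KM17} for this equation and \cite{Hai14,CH16,BCCH} for the general theory.

In the scalar case, Sauer and Steele \cite{SS26}, building on \cite{ES26}, recently proved global existence for the generalised KPZ equation in the full subcritical regime. They expand around a deterministic profile to show that the supremum norm controls the solution, and they bound that norm by comparison. Systems have no comparison principle. Their global theory, due to Funaki and Hoshino \cite{FH17} and Hairer and Mattingly \cite{HM18}, rests instead on the \emph{trilinear condition}: $D=1$, $V=0$, and Assumption~\ref{ass} holds for the particular inner product given by $(\sigma\sigma^\top)^{-1}$. White noise is then invariant for the slope. In general, the condition is destroyed by an arbitrarily small change in the strength of one component of the noise.

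We keep the expansion around a deterministic profile and replace comparison by an energy estimate. The argument has two ingredients.
\begin{enumerate}
\item The linear response to the noise around a large random profile obeys the same bounds as white noise, up to a controlled loss. We prove this by weighted energy estimates whose length scale follows the speed of the profile.
\item On a time window adapted to the size of the profile, all higher-order terms together change the energy by a bounded amount, up to a fraction of the dissipation. The number of windows is in turn bounded by the energy and the dissipation.
\end{enumerate}
Together they give the following.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds, and let $h(0)\in C^\theta$ with $\theta\in(0,\frac12)$.
\begin{enumerate}
\item[(i)] For all $V$ and $\sigma$, almost surely $T_*=\infty$. Moreover, there is a deterministic $C$ such that almost surely $\sup_{t\ge0}e^{-Ct}\operatorname{osc}_{\T}h(t,\cdot)<\infty$.
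\item[(ii)] If $|V|+|\sigma|$ is small enough, depending only on $B$ and $D$, and $\theta\le\frac25$, then the laws of $\p_xh(t)$, $t\ge1$, are tight in $C^{\theta-1}$. The process $\p_xh$ then has an invariant probability measure.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:two}
Let $d=2$. Theorem~\ref{thm:main} applies in each of the following cases.
\begin{enumerate}
\item[(a)] $D$ is a positive scalar and $B(e,\cdot)$ is diagonalisable over $\R$ for every $e\in\R^2$.
\item[(b)] $D$ is diagonal and positive, and $B(e,e)=(\frac12\kappa_1e_1^2+\frac12\kappa_2e_2^2,\ \kappa_3e_1e_2)$ with $\kappa_2\kappa_3>0$. This is the model of Erta\c s and Kardar \cite{EK92}.
\end{enumerate}
\end{corollary}

\begin{remark}
Unlike the argument of \cite{SS26}, ours is not pathwise: it uses that the noise is white in time. It also does not reach noise rougher than white. The formal calculation in Section~\ref{sec:linear} indicates that white noise is the endpoint of the method.
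\end{remark}

Global results for scalar equations of KPZ type go back to the Cole--Hopf transform \cite{BG97}; see also \cite{GP17,ZZZ22}. For systems of the form \eqref{eq:KPZ} that do not reduce to scalar equations, we know of no earlier global result with white noise outside the trilinear case and the perturbations of it allowed by Girsanov's theorem. The work closest in method is that of Hairer and Rosati \cite{HR24} and Hairer and Zhao \cite{HZ24} on the two-dimensional Navier--Stokes equations. From it we take the use of a solution-dependent frequency threshold, and from \cite{HZ24} the treatment of the lowest frequencies of the noise as a martingale. These arguments use that the linear solution misses $L^2$ only logarithmically, whereas ours misses it by half a derivative. Stochastic objects built around a large background appear in the work of Bringmann and Cao \cite{BC24}. Returning the nonlinear remainder to the finite-energy part after each time step is Bourgain's high-low method \cite{Bou98}.

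Section~\ref{sec:linear} treats the linear response and Section~\ref{sec:global} proves the main results. The expansion on a single window is the only quantitative input from regularity structures, and we defer its proof to Section~\ref{sec:window}.

\subsubsection*{Notation}
We work in an orthonormal basis in which $D$ is diagonal, with least eigenvalue $d_0$. We write $\p=\p_x$ and $A(w)=2B(w,\cdot)$, which is a symmetric matrix. We fix $N$ and set $u=\p h^N$ and $dW=\xi^Ndt$. No constant depends on $N$. Implicit constants may depend on $B$, $D$ and an upper bound for $\varsigma=|\sigma|+|V|^{1/2}$. We write $\|\cdot\|_p$ for the norm of $L^p(\T)$ and $\|\cdot\|=\|\cdot\|_2$. In $\|\cdot\|_\infty$ we take the maximum over components.

The symbol of the multiplier $\Pi_{<\lambda}$ is a rescaled smooth even cutoff, equal to $1$ for $|k|\le\lambda/2$ and to $0$ for $|k|\ge\lambda$. We set $\Pi_{\ge\lambda}=1-\Pi_{<\lambda}$ and $\Delta_\lambda=\Pi_{<2\lambda}-\Pi_{<\lambda}$. Fix $a=\frac1{100}$ and $\beta=\frac12+2a$. For $\Lambda\ge1$ define
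\[
|f|_\Lambda=\Lambda^{\beta-1}\sup_{t\le\Lambda^{-2}}t^{\beta/2}\|e^{t\p^2}f\|_\infty,\qquad
[f]_\Lambda=\Lambda^{\beta-\frac12}\sup_{t\le\Lambda^{-2}}t^{\beta/2}\|e^{t\p^2}f\|_4 .
\]
Then $\|f\|_{-\beta}:=|f|_1$ is the $C^{-\beta}$ norm, and $|f|_\Lambda$ is the $C^{-\beta}$ norm of $\Lambda^{-1}f(\cdot/\Lambda)$. We use freely that
\begin{gather*}
\Lambda^{-1}\|f\|_{-\beta}\le|f|_\Lambda\le\Lambda^{\beta-1}\|f\|_{-\beta},\qquad [f]_\Lambda\lesssim\Lambda^{1/2}|f|_\Lambda,\\
\|\Pi_{<\Lambda}f\|_\infty\lesssim\Lambda|f|_\Lambda,\qquad \|\Pi_{\ge\Lambda}f\|_{-\beta}\lesssim\Lambda^{1-\beta}|f|_\Lambda .
\end{gather*}

\section{The Linear Response to the Noise}\label{sec:linear}

We start with a formal calculation for $V=0$. Suppose that $u$ has a large regular part $w$ with $\|w\|_\infty\approx\Lambda$. Above frequency $\Lambda$ the nonlinearity is a perturbation. Below it, the noise supplies energy at rate $\Lambda^3$, which the dissipation cannot absorb. Let $Y$ solve the equation linearised around $w$. Then $w=u-Y$ solves
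\[
\p_tw=D\p^2w+\p\big(B(w,w)+B(Y,Y)\big).
\]
If $Y$ resembles white noise cut off at frequency $\Lambda$, then $B(Y,Y)$ has size $\Lambda$, and
\[
\tfrac{d}{dt}\|w\|^2+d_0\|\p w\|^2\lesssim\Lambda^2\lesssim\|w\|\,\|\p w\| .
\]
This gives exponential growth with no room to spare. Even an extra factor $\log\Lambda$ would lead to a differential inequality that allows explosion.

Since $w$ depends on the noise, $Y$ is not Gaussian, and $w$ could amplify or focus it. We therefore use a modified response. It is built one frequency at a time, is damped, and is transported skew-symmetrically.

Fix $T>0$ and $\delta\in(0,1)$, and let $E$ be large depending on both. Let $\mu$ be the dyadic number with $\delta^{-6}E\le\mu^3<8\delta^{-6}E$. For dyadic $\lambda\ge\mu$ put
\[
b_\lambda=\delta^2\mu^{1/2}\lambda^{3/2}.
\]
Let $w$ be an adapted field with $\|\p w\|_\infty$ locally integrable in time, and let $s(t)\ge\|w(t)\|_\infty$ be adapted and locally bounded. Write $A=A(w)$ and $\chi_\lambda=\mathbf 1_{s\le b_\lambda}$. Let $m_\lambda=\Pi_{<\lambda/4}$. Let $\tilde\Delta_\lambda$ be a rescaled smooth multiplier supported in $\lambda/4\le|k|\le4\lambda$ with $\tilde\Delta_\lambda\Delta_\lambda=\Delta_\lambda$. Define $Z_\lambda$ by $Z_\lambda(0)=0$ and
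\[
dZ_\lambda=\Big(D(\p^2-\lambda^2m_\lambda)Z_\lambda+\chi_\lambda\big(A\p Z_\lambda+\tfrac12(\p A)Z_\lambda\big)\Big)dt+\Delta_\lambda\p\sigma\,dW .
\]
Set $Y=\sum_{\lambda\ge\mu}\tilde\Delta_\lambda Z_\lambda$, which is a finite sum. Since $\tilde\Delta_\lambda m_\lambda=0$, we have
\begin{equation}\label{eq:Y}
dY=\big(D\p^2Y+\p(AY)-\p R\big)dt+\Pi_{\ge\mu}\p\sigma\,dW,
\end{equation}
where $R=\sum_\lambda R_\lambda$ and
\[
R_\lambda=A\tilde\Delta_\lambda Z_\lambda-\chi_\lambda\tilde\Delta_\lambda(AZ_\lambda)+\tfrac12\chi_\lambda\p^{-1}\tilde\Delta_\lambda\big((\p A)Z_\lambda\big).
\]
For a small constant $c_1$ chosen below, we define averaged speeds and a local energy by
\begin{gather*}
\bar s_\lambda(t)=c_1\lambda^2\int_0^te^{-c_1\lambda^2(t-r)}s(r)\,dr,\qquad \bar s=\sup_{\lambda\ge\mu}\bar s_\lambda,\\
\zeta_\lambda(x)^2=\int_\T\frac{\lambda|Z_\lambda(y)|^2}{(1+\lambda|x-y|)^2}\,dy .
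\end{gather*}
Note that $|\tilde\Delta_\lambda Z_\lambda|\lesssim\zeta_\lambda$.

\begin{lemma}\label{lem:mart}
Let $F\ge0$ be a continuous semimartingale with $F(0)=0$. Suppose that
\[
dF\le\lambda^2(f-cF)\,dt+dM,\qquad d\langle M\rangle\le C\lambda^2F\,dt,
\]
for a local martingale $M$ and a constant $f\in[1,\lambda^2]$. If $\lambda\ge T+2$, then $\sup_{t\le T+1}F\lesssim f+\log\lambda$ outside an event of probability $\lambda^{-3}$.
\end{lemma}

\begin{proof}
For $\eps=c/C$, the drift of $e^{\eps F}$ is at most $\eps\lambda^2(f-cF/2)e^{\eps F}\le\eps\lambda^2fe^{2\eps f/c}$. The maximal inequality for nonnegative supermartingales bounds the probability that $F$ reaches $x$ by $(1+\eps\lambda^5e^{2\eps f/c})e^{-\eps x}$.
\end{proof}

\begin{lemma}\label{lem:local}
Outside an event of probability $O(\mu^{-1})$, for all $\lambda\ge\mu$ and $t\le T+1$,
\[
\|\zeta_\lambda\|_\infty^2\lesssim|\sigma|^2\min\Big\{b_\lambda,\ \lambda\Big(1+\frac{\bar s_\lambda}\lambda\Big)^{1+2a}\log\lambda\Big\},\qquad
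\|\zeta_\lambda\|_4^4\lesssim|\sigma|^4\lambda^2\Big(1+\frac{\bar s_\lambda}\lambda\Big)^{3/2},
\]
and $\|Z_\lambda\|^2\lesssim|\sigma|^2\lambda$.
\end{lemma}

\begin{proof}
By linearity we may take $|\sigma|=1$. We drop the index $\lambda$ from $Z$, $\zeta$, $m$ and $\chi$. Let $L(t)\ge\ell_0/\lambda$ be adapted and absolutely continuous, and set
\[
\phi_{x_0}(x)=\big(1+|x-x_0|/L\big)^{-1-a},\qquad F_{x_0}=\int\phi_{x_0}|Z|^2 .
\]
Then $\zeta(x_0)^2\le\lambda F_{x_0}$. The function $\psi=\phi_{x_0}^{1/2}$ satisfies $|\psi(x)/\psi(y)-1|\le|x-y|/L$. By Schur's test and an integration by parts,
\[
\big\langle\psi^2Z,D(\lambda^2m-\p^2)Z\big\rangle\ge\big\langle\psi Z,D(\lambda^2m-\p^2)\psi Z\big\rangle-C\ell_0^{-1}\lambda^2F_{x_0}\ge c\lambda^2F_{x_0},
\]
once the constant $\ell_0$ is large. Since $A$ is symmetric,
\[
2\big\langle\phi_{x_0}Z,A\p Z+\tfrac12(\p A)Z\big\rangle=-\int\p\phi_{x_0}\,\langle Z,AZ\rangle\lesssim\frac sLF_{x_0}.
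\]
The noise has pointwise variance $O(\lambda^3)\,dt$, and $\int\phi_{x_0}\lesssim L$. It\^o's formula therefore gives
\begin{equation}\label{eq:weighted}
dF_{x_0}\le\Big(-c\lambda^2+\frac{C\chi s+(1+a)\dot L_+}{L}\Big)F_{x_0}\,dt+C\lambda^3L\,dt+2\langle\phi_{x_0}Z,\Delta_\lambda\p\sigma\,dW\rangle .
\end{equation}
The last term has bracket at most $C\lambda^2F_{x_0}\,dt$. We now apply Lemma~\ref{lem:mart} four times. To take suprema over $x_0$, it suffices to use a grid of mesh $1/\lambda$.

First, the same calculation with weight $1$ gives $\|Z\|^2\lesssim\lambda$.

Second, take $L=C'b_\lambda\lambda^{-2}$ with $C'$ large. Then $C\chi s/L\le c\lambda^2/2$ and $\lambda L\ge\ell_0+\log\lambda$. Hence $F_{x_0}\lesssim\lambda L$, and so $\zeta^2\lesssim b_\lambda$.

Third, take
\[
L=\frac{\ell_0}\lambda+\frac{C_1\bar s_\lambda}{c_1\lambda^2},\qquad \ell=\lambda L,\qquad q_{x_0}=\ell^{-1-2a}F_{x_0}.
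\]
Then $C_1s-c_1\lambda^2L\le\dot L\le C_1s$. The coefficient of $q_{x_0}$ in its own drift is at most
\[
-c\lambda^2+\frac{Cs+(1+a)\dot L_+-(1+2a)\dot L}{L}\le-(c-2c_1)\lambda^2+(C-aC_1)\frac sL .
\]
Choose $c_1=c/4$ and $C_1=C/a$. This gives
\[
dq_{x_0}\le\lambda^2(C-\tfrac c2q_{x_0})\,dt+dM_{x_0},\qquad d\langle M_{x_0}\rangle\lesssim\lambda^2q_{x_0}\,dt .
\]
Thus $\sup_{x_0}q_{x_0}\lesssim\log\lambda$, which is the second bound on $\|\zeta\|_\infty$.

Fourth, we remove the logarithm on average. Let $F=\lambda^{1/2}\int q_{x_0}^4\,dx_0$, stopped when the last bound fails. Its drift is at most $\lambda^2(C\lambda^{1/2}-c'F)$. Put $\Phi=\int q_{x_0}^3\phi_{x_0}\,dx_0$. By Cauchy--Schwarz, $\Phi^2\lesssim L\int q_{x_0}^6\phi_{x_0}\,dx_0$. The bracket of $F$ therefore grows at rate at most a constant times
\[
\lambda^3\ell^{-2-4a}\|\Phi Z\|^2\lesssim\lambda^2\int q_{x_0}^7\,dx_0\lesssim\lambda^2F .
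\]
Hence $\int q_{x_0}^4\,dx_0\lesssim1$. Finally, by H\"older's inequality,
\[
\int\zeta^4\le\Big(\int\zeta^2\Big)^{2/3}\Big(\int\zeta^8\Big)^{1/3}\lesssim\lambda^2\ell^{4(1+2a)/3}\le\lambda^2\ell^{3/2}.
\]
The failure probabilities sum to $O(\mu^{-1})$.
\end{proof}

\begin{prop}\label{prop:Y}
Outside the event of Lemma~\ref{lem:local}, for $t\le T+1$ and all $\Lambda\ge\max\{\mu,\bar s(t)\}$,
\begin{gather}
|Y|_\Lambda\lesssim\Lambda^{-\frac12+a},\qquad [Y]_\Lambda\lesssim|\sigma|,\label{eq:Ybound}\\
\|R\|\lesssim\delta\|\p w\|+\delta s^2E^{-1/2},\qquad\|R\|_\infty\lesssim\delta\|\p w\|_\infty+s^{3/2}.\label{eq:Rbound}
\end{gather}
\end{prop}

\begin{proof}
We have
\[
|Y|_\Lambda\lesssim\Lambda^{-1}\sum_\lambda\Big(1\wedge\frac\Lambda\lambda\Big)^\beta\|\zeta_\lambda\|_\infty,\qquad
[Y]_\Lambda\lesssim\Lambda^{-1/2}\sum_\lambda\Big(1\wedge\frac\Lambda\lambda\Big)^\beta\|\zeta_\lambda\|_4 .
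\]
Inserting Lemma~\ref{lem:local} and using $\beta>\frac12$ gives \eqref{eq:Ybound}.

If $\chi_\lambda=1$, the first two terms of $R_\lambda$ form a commutator. By Cauchy--Schwarz,
\[
|R_\lambda(x)|^2\lesssim\zeta_\lambda(x)^2\int\frac{\lambda}{(1+\lambda|y|)^{10}}\Big(|w(x+y)-w(x)|^2+\lambda^{-2}|\p w(x+y)|^2\Big)dy .
\]
So for $p\in\{2,\infty\}$ we get $\|R_\lambda\|_p\lesssim\lambda^{-1}b_\lambda^{1/2}\|\p w\|_p=\delta(\mu/\lambda)^{1/4}\|\p w\|_p$, which is summable.

If $\chi_\lambda=0$, then $\|R_\lambda\|\lesssim s\lambda^{1/2}$ and $\|R_\lambda\|_\infty\lesssim sb_\lambda^{1/2}$. Both sums are dominated by the largest such $\lambda$. For it we have $b_\lambda<s$, and hence $\lambda\le\lambda^3\mu^{-2}=b_\lambda^2\delta^{-4}\mu^{-3}\le\delta^2s^2/E$.
\end{proof}

\section{Global-in-Time Existence for Coupled KPZ}\label{sec:global}

We first describe a single window. Let $K$ be a large constant, let $\tau=\Lambda^{-2}$, and suppose that $K\|w_0\|_\infty\le\Lambda$. The deterministic profile is the solution of
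\[
\p_t\bar w=D\p^2\bar w+\p B(\bar w,\bar w),\qquad\bar w(0)=w_0 .
\]
A contraction argument for the mild formulation gives, for $t\le\tau$,
\begin{equation}\label{eq:det1}
\|\bar w(t)\|_\infty\le2\|w_0\|_\infty,\qquad\|\p\bar w(t)\|_\infty\lesssim t^{-1/2}\|w_0\|_\infty .
\end{equation}
Write $\cD=\int_0^\tau\|\p\bar w\|^2dt$. By Assumption~\ref{ass}, $\langle\bar w,\p B(\bar w,\bar w)\rangle_{L^2}=0$. Also $\frac d{dt}\|\p\bar w\|^2\lesssim\Lambda^2\|\p\bar w\|^2$. Hence
\begin{equation}\label{eq:det2}
\|\bar w(\tau)\|^2+2d_0\cD\le\|w_0\|^2,\qquad\|\p\bar w(\tau)\|^2\lesssim\Lambda^2\cD .
\end{equation}

Let $A=A(\bar w)$. Let $P(t,r)$ and $Q(t,r)$ be the propagators of $D\p^2+\p(A\,\cdot)$ and of $D\p^2+A\p$ respectively. Then $P\p=\p Q$, and $Q$ preserves constants. Let $p_t$ be a periodised Gaussian kernel of variance $Ct$. Since $\|A\|_\infty\lesssim\Lambda$, the Duhamel series gives the following bounds for $0\le r<t\le\tau$, the first line being for the kernels:
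\begin{gather}
|P(t,r)|+|Q(t,r)|\lesssim p_{t-r},\qquad|\p Q(t,r)|\lesssim(t-r)^{-1/2}p_{t-r},\label{eq:kernel}\\
\|P(t,0)f\|_\infty\lesssim\Lambda^{1-\beta}t^{-\beta/2}|f|_\Lambda,\qquad
\|P(t,0)f\|_4\lesssim\Lambda^{\frac12-\beta}t^{-\beta/2}[f]_\Lambda .\label{eq:smoothing}
\end{gather}

\begin{lemma}\label{lem:window}
Let $K$ and $\Lambda$ be large enough. Suppose that $u(0)=w_0+y_0$, where $w_0$ and $y_0$ are deterministic, have mean zero, and satisfy $K\|w_0\|_\infty\le\Lambda$ and $|y_0|_\Lambda\le\Lambda^{-2/5}$. Then
\[
u(\tau)=\bar w(\tau)+P(\tau,0)y_0+\int_0^\tau\p Q(\tau,r)\sigma\,dW_r+\p(H+H'),
\]
where $H$ is a polynomial of degree at most two in the noise and
\begin{equation}\label{eq:H}
\EE\|H\|^2\lesssim\Lambda^{-2}\big(\varsigma+[y_0]_\Lambda\big)^4 .
\end{equation}
Outside an event of probability $O(\Lambda^{-10})$,
\begin{equation}\label{eq:Hprime}
\|H'\|_\infty\lesssim\Lambda^{-6/5},\qquad|\p(H+H')|_\Lambda\lesssim\Lambda^{-4/5},\qquad\sup_{t\le\tau}|u(t)|_\Lambda\lesssim1 .
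\end{equation}
\end{lemma}

We prove this in Section~\ref{sec:window}. The essential point is that \eqref{eq:H} has no logarithmic loss.

We now fix $K$ so large that Lemma~\ref{lem:window} applies and that, for all $\Lambda'\in[\Lambda/2,3\Lambda]$,
\begin{equation}\label{eq:contract}
\|\Pi_{\ge K\Lambda}Q(\tau,0)f\|\le\tfrac1{10}\|f\|,\qquad|\Pi_{\ge K\Lambda}P(\tau,0)f|_{\Lambda'}\le\tfrac1{10}|f|_\Lambda .
\end{equation}
This is possible, since \eqref{eq:kernel} and \eqref{eq:smoothing} give these bounds with the factors $CK^{-1}$ and $CK^{-\beta}$. Implicit constants may now depend on $K$. Define an increasing family of sets by
\[
\cB_E=\Big\{w+y:\ \textstyle\int w=\int y=0,\ \|w\|^2\le E,\ \|w\|_\infty\le E^{2/3},\ \|y\|_{-\beta}\le1\Big\}.
\]

\begin{prop}\label{prop:epoch}
There is $T>0$ such that the following holds for all large $E$. If $u(0)\in\cB_E$, then there is a stopping time $\vartheta\in[T/2,T]$ such that, with probability at least $1-E^{-1/20}$,
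\[
\sup_{t\le\vartheta}\|u(t)\|_{-\beta}\le E^2\qquad\text{and}\qquad u(\vartheta)\in\cB_{4E}.
\]
If $\varsigma$ is small enough, the same holds with $\cB_{E/2}$ in place of $\cB_{4E}$.
\end{prop}

\begin{proof}
We choose $\delta$ and $T$ at the end. All $o(\cdot)$ terms refer to $E\to\infty$ with $\delta$ and $T$ fixed.

\medskip\noindent\emph{Step 1: the scheme.}
We construct stopping times $t_n$, scales $\Lambda_n$ and decompositions
\[
u(t_n)=w_n+y_n,\qquad y_n=Y(t_n)+\p\rho_n,\qquad K\|w_n\|_\infty\le\Lambda_n .
\]
Write $u(0)=w+y$ as in the definition of $\cB_E$. Start with
\[
t_0=0,\qquad\Lambda_0=2KE^{2/3},\qquad w_0=w+\Pi_{<\Lambda_0}y,\qquad\rho_0=\p^{-1}\Pi_{\ge\Lambda_0}y .
\]
Then $\|w_0\|^2\le E+o(E)$ and $\|\rho_0\|+|\p\rho_0|_{\Lambda_0}\lesssim\Lambda_0^{\beta-1}$.

Given step $n$, put $\tau_n=\Lambda_n^{-2}$ and $t_{n+1}=t_n+\tau_n$. On $[t_n,t_{n+1})$, let $\bar w_n$ be the deterministic profile started from $w_n$, with dissipation $\cD_n$ and propagators $P,Q$. On this window we run the construction of Section~\ref{sec:linear} with $w=\bar w_n$ and $s=s_n:=2\|w_n\|_\infty$. Let $H_n,H_n'$ be given by Lemma~\ref{lem:window}, applied conditionally on $\mathcal F_{t_n}$. Set
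\begin{gather*}
g_n=\int_{t_n}^{t_{n+1}}\p Q(t_{n+1},r)\sigma\Pi_{<\mu}\,dW_r,\qquad F_n=\int_{t_n}^{t_{n+1}}Q(t_{n+1},r)R(r)\,dr,\\
G_n=Q(t_{n+1},t_n)\rho_n+H_n+H_n' .
\end{gather*}
By Lemma~\ref{lem:window} and \eqref{eq:Y},
\[
u(t_{n+1})=\bar w_n(t_{n+1})+Y(t_{n+1})+g_n+\p F_n+\p G_n .
\]
We may therefore define
\begin{gather*}
\Theta_n=F_n+\Pi_{<K\Lambda_n}G_n,\qquad w_{n+1}=\bar w_n(t_{n+1})+g_n+\p\Theta_n,\qquad\rho_{n+1}=\Pi_{\ge K\Lambda_n}G_n,\\
\Lambda_{n+1}=\max\big\{\Lambda_n/2,\ K\|w_{n+1}\|_\infty,\ E^{1/2},\ \bar s(t_{n+1})\big\}.
\end{gather*}
We stop at the first index $n_*$ at which one of the conditions
\begin{equation}\label{eq:stop}
t_n<T,\qquad\|w_n\|^2\le3E,\qquad n+\Lambda_n\le E^{1+a},\qquad|y_n|_{\Lambda_n}\le\Lambda_n^{-2/5}
\end{equation}
fails. After time $t_{n_*}$ we set $w=s=0$. Note that $\tau_n\le1/E$, so that $t_{n_*}\le\min\{2T,T+1\}$.

\medskip\noindent\emph{Step 2: the good event.}
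We discard the event of Lemma~\ref{lem:local}, and the events on which \eqref{eq:Hprime} fails for some $n<n_*$.

Let $X$ be the stochastic integral defining $g_n$, computed with $A=0$ and variable upper limit. Duhamel's formula and Bernstein's inequality give $\|g_n\|_\infty\lesssim\mu^{1/2}\sup_t\|X\|$. Since $\tau_n\mu^3\le8\delta^{-6}$, all conditional moments of $\sup_t\|X\|$ are bounded. So we may also discard the event that $\|g_n\|_\infty>\Lambda_n^{1/2}$ for some $n<n_*$.

Next, write $\EE_n$ for expectation given $\mathcal F_{t_n}$. By \eqref{eq:kernel}, $\EE_n\|g_n\|^2\lesssim\varsigma^2\tau_n\mu^3$. Consider the three martingales, stopped at $n_*$, with increments
\[
\langle\bar w_n(t_{n+1}),g_n\rangle,\qquad\|g_n\|^2-\EE_n\|g_n\|^2,\qquad\Lambda_n^2\big(\|H_n\|^2-\EE_n\|H_n\|^2\big).
\]
Their conditional variances are at most constant multiples of $\tau_n\mu^2E$, of $(\tau_n\mu^3)^2$ and of $\Lambda_n^{4/5}$. For the last two we used Gaussian hypercontractivity, together with \eqref{eq:H} and $[y_n]_{\Lambda_n}\lesssim\Lambda_n^{1/10}$. By \eqref{eq:stop}, each total variance is $O(E^{1.82})$. By Doob's inequality, all three martingales stay below $E^{0.95}$ outside an event of probability $O(E^{-0.08})$, which we discard too.

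The discarded events have total probability at most $E^{-1/20}$ for large $E$. From now on we work on their complement, with $j<n\le n_*$.

\medskip\noindent\emph{Step 3: bounds in the supremum norm.}
By \eqref{eq:Rbound}, \eqref{eq:det1} and \eqref{eq:kernel}, we have $\|\p F_j\|_\infty\lesssim\delta\Lambda_j+\Lambda_j^{1/2}$. By \eqref{eq:Ybound} and \eqref{eq:stop}, $|\p\rho_j|_{\Lambda_j}\lesssim\Lambda_j^{-2/5}$, and so $\|\p\Pi_{<K\Lambda_j}G_j\|_\infty\lesssim\Lambda_j^{3/5}$. Therefore
\begin{equation}\label{eq:kick}
\|w_{j+1}-\bar w_j(t_{j+1})\|_\infty\lesssim\delta\Lambda_j .
\end{equation}
Each $\bar s_\lambda$ is a moving average of $s$, so
\begin{equation}\label{eq:average}
\bar s(t_{j+1})\le\max\{\bar s(t),s_j\}\qquad\text{for all }t\in[t_j,t_{j+1}] .
\end{equation}
Taking $t=t_j$ gives $\bar s(t_{j+1})\le\Lambda_j$. For small $\delta$ it follows that $\Lambda_j/2\le\Lambda_{j+1}\le3\Lambda_j$. Then \eqref{eq:contract} and \eqref{eq:Hprime} give
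\begin{align*}
|\p\rho_{j+1}|_{\Lambda_{j+1}}&\le\tfrac1{10}|\p\rho_j|_{\Lambda_j}+C\Lambda_j^{-4/5},\\
\Lambda_{j+1}\|\rho_{j+1}\|&\le\tfrac3{10}\Lambda_j\|\rho_j\|+C\Lambda_j\|H_j+H_j'\| .
\end{align*}
Iterating, we obtain
\begin{gather}
|\p\rho_n|_{\Lambda_n}\lesssim2^{-n}\Lambda_n^{\beta-1}+\Lambda_n^{-4/5},\label{eq:rho1}\\
\sum_{j<n}\Lambda_j^2\|G_j\|^2\lesssim\Lambda_0^{2\beta}+\sum_{j<n}\Lambda_j^2\|H_j+H_j'\|^2 .\label{eq:rho2}
\end{gather}
By \eqref{eq:rho1} and \eqref{eq:Ybound}, the last condition in \eqref{eq:stop} holds at $n_*$. They also give
\[
[y_j]_{\Lambda_j}^4\lesssim\varsigma^4+2^{-j}\Lambda_j^{8a}+\Lambda_j^{-6/5}.
\]
We insert this in \eqref{eq:H}, and use \eqref{eq:Hprime}, \eqref{eq:rho2} and the third martingale. The result is
\begin{equation}\label{eq:G}
\sum_{j<n}\Lambda_j^2\|G_j\|^2\lesssim\varsigma^4n+o(E).
\end{equation}

\medskip\noindent\emph{Step 4: counting the windows.}
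Put
\[
J=\sum_{j\le n}\Lambda_j^2,\qquad S=\sum_{j\le n}s_j^2,\qquad\mathbf D=\sum_{j<n}\cD_j .
\]
We view $\Lambda$ and $s$ as step functions on $[0,t_n)$. Since $\tau_j\Lambda_j^2=1$ and $s_j\le\Lambda_j$, we have
\begin{equation}\label{eq:count}
\int\Lambda^4dt\le J,\qquad\int s^4dt\le S\le J,\qquad n=\int\Lambda^2dt\le(t_nJ)^{1/2}.
\end{equation}
Agmon's inequality and \eqref{eq:det2} give $\|\bar w_j(t_{j+1})\|_\infty^2\lesssim E^{1/2}\Lambda_j\cD_j^{1/2}$. Together with \eqref{eq:kick}, this yields
\[
S\lesssim\Lambda_0^2+(EJ\mathbf D)^{1/2}+\delta^2J .
\]
Let $\mathcal Ms$ be the Hardy--Littlewood maximal function of $s\mathbf 1_{[0,t_n)}$. By \eqref{eq:average}, $\bar s(t_{j+1})\lesssim\mathcal Ms(t)$ on the $j$th window. The maximal inequality in $L^4$ then gives
\[
\sum_{j<n}\bar s(t_{j+1})^2\lesssim\int(\mathcal Ms)^2\Lambda^2dt\lesssim(SJ)^{1/2}.
\]
By the definition of $\Lambda_{j+1}$,
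\[
J\le\Lambda_0^2+\tfrac14J+K^2S+nE+C(SJ)^{1/2}.
\]
For small $\delta$, these inequalities and Young's inequality imply
\begin{equation}\label{eq:J}
J\lesssim E^{4/3}+E^2t_n+E\mathbf D .
\end{equation}

\medskip\noindent\emph{Step 5: the energy estimate.}
By \eqref{eq:det2},
\[
2\big|\langle\bar w_j(t_{j+1}),\p\Theta_j\rangle\big|\le2\|\p\bar w_j(t_{j+1})\|\,\|\Theta_j\|\le d_0\cD_j+C\Lambda_j^2\|\Theta_j\|^2 .
\]
Expanding $\|w_{j+1}\|^2$ therefore gives
\[
\|w_{j+1}\|^2+d_0\cD_j\le\|w_j\|^2+2\langle\bar w_j(t_{j+1}),g_j\rangle+2\|g_j\|^2+C\big(\Lambda_j^2\|\Theta_j\|^2+\|\p\Theta_j\|^2\big).
\]
The function $F_j$ is the final value of the solution of $\p_tF=D\p^2F+A\p F+R$ with zero initial data. The $H^1$ energy estimate for this equation, followed by \eqref{eq:Rbound}, gives
\[
\Lambda_j^2\|F_j\|^2+\|\p F_j\|^2\lesssim\int_{t_j}^{t_{j+1}}\|R\|^2dt\lesssim\delta^2\cD_j+\delta^2E^{-1}\tau_js_j^4 .
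\]
The other part of $\Theta_j$ contributes $O(\Lambda_j^2\|G_j\|^2)$. We sum over $j$ and use \eqref{eq:G}, \eqref{eq:count} and the first two martingales:
\[
\|w_n\|^2+d_0\mathbf D\le E+o(E)+C\big(\delta^2\mathbf D+\delta^2J/E+\varsigma^2\mu^3t_n+\varsigma^4n\big).
\]
By \eqref{eq:count}, $n\le\delta^2J/E+\delta^{-2}Et_n$. Inserting \eqref{eq:J} and taking $\delta$ small, we arrive at
\begin{equation}\label{eq:energy}
\|w_n\|^2+\tfrac12d_0\mathbf D\le E+o(E)+\omega Et_n,\qquad\omega=C\big(\delta^2+\varsigma^2\delta^{-6}\big).
\end{equation}

Suppose that $2\omega T\le1$. Then $\|w_n\|^2\le2E+o(E)$ and $\mathbf D\lesssim E$. By \eqref{eq:J} and \eqref{eq:count}, $J\lesssim(1+T)E^2$ and $n+\Lambda_n\lesssim(1+T)E$. So only the first condition in \eqref{eq:stop} can fail at $n_*$, which means that $t_{n_*}\ge T$. By \eqref{eq:Hprime}, $\|u(t)\|_{-\beta}\lesssim(1+T)E$ for all $t\le T$.

\medskip\noindent\emph{Step 6: the restart.}
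The windows with $\Lambda_n>E^{3/5}$ have total length at most $JE^{-12/5}=o(1)$. Suppose that $t_n\in[T/2,T)$ and $\Lambda_n\le3E^{3/5}$. Then $n\ge ET/2$, so \eqref{eq:rho1} and \eqref{eq:Ybound} give $|y_n|_{\Lambda_n}\lesssim\Lambda_n^{-1/2+a}$. Consequently
\[
\|\Pi_{\ge\Lambda_n}y_n\|_{-\beta}\lesssim\Lambda_n^{-a},\qquad\|\Pi_{<\Lambda_n}y_n\|_\infty=o(E^{1/2}),\qquad\|w_n\|_\infty\lesssim E^{3/5}.
\]
Adding $\Pi_{<\Lambda_n}y_n$ to $w_n$ shows that $u(t_n)\in\cB_{4E}$. If also $\|w_n\|^2\le E/4$, it shows that $u(t_n)\in\cB_{E/2}$.

For the first claim, fix a small $\delta$ and put $T=1/(2\omega)$. Let $\vartheta$ be the first such $t_n$, or $T$ if there is none.

For the second claim, assume $\varsigma\le1$, $T\ge1$ and $2\omega T\le1$. The norm $\|\bar w_j\|$ decreases in time. By Poincar\'e's inequality and \eqref{eq:kick},
\[
\sum_{j<n_*}\tau_j\|w_{j+1}\|^2\lesssim\sum_{j<n_*}\cD_j+\delta^2n_*\lesssim E,
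\]
with a constant independent of $T$ and $\delta$. So the windows with $\|w_{j+1}\|^2>E/4$ have total length at most some $C_*=C_*(B,D)$. Choose $T=4C_*+4$, then $\delta$, and then $\varsigma$ so that $2\omega T\le1$. Some $t_n\in[T/2,T)$ now has both $\Lambda_n\le3E^{3/5}$ and $\|w_n\|^2\le E/4$. We let $\vartheta$ be the first of these, or $T$ if there is none.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $h(0)\in C^{1/2-a}$. Then $u(0)\in\cB_E$ for all large $E$. Apply Proposition~\ref{prop:epoch} repeatedly at the levels $4^kE$, using the strong Markov property. Each application supplies the decomposition needed for the next. With probability at least $1-CE^{-1/20}$,
\[
\|u(t)\|_{-\beta}\le16^{2t/T}E^2\qquad\text{for all }t\ge0 .
\]
This is uniform in $N$. Since $h^N\to h$ before time $T_*$, the slope $\p h$ obeys the same bound on $[0,T_*)$ with the same probability. On that event $T_*=\infty$. Letting $E\to\infty$ proves (i) for such data. For general data, apply this to $h(t_0)$ on the event $\{T_*>t_0\}$, and let $t_0\downarrow0$.

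For (ii), the Markov property again reduces us to $h(0)\in C^{1/2-a}$. Fix $t$ and a large $E_0$, and put $E(r)=2^{(t-r)/T}E_0$. At each successive restart time $\vartheta_k\le t$, apply the second part of Proposition~\ref{prop:epoch} at level $E(\vartheta_k)$. This can be iterated, because $E(\vartheta_k)/2\le E(\vartheta_{k+1})$. The levels decrease geometrically, and the last one used lies in $[E_0,2E_0]$. Hence
\[
\mathbb P\big(\|u(t)\|_{-\beta}>4E_0^2\big)\lesssim E_0^{-1/20},
\]
uniformly in $t$ and $N$. The bound passes to $\p h$. Since $C^{-\beta}$ embeds compactly in $C^{\theta-1}$, this proves tightness. By (i) and continuity in the initial data, $\p h$ is a Feller process on the closure of the smooth mean-zero functions in $C^{\theta-1}$. The Krylov--Bogoliubov theorem gives an invariant measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
For (b), use the inner product with matrix $\operatorname{diag}(1,\kappa_2/\kappa_3)$.

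Part (a) follows from the classical fact that strongly hyperbolic $2\times2$ systems are symmetrisable \cite{Str67}, which we recall. On trace-free matrices, the form $\operatorname{tr}(MM')$ has signature $(2,1)$. By hypothesis it is positive definite on the space of trace-free parts $M$ of the matrices $B(e,\cdot)$. So this space is orthogonal to some trace-free $\mathsf J$ with $\mathsf J^2=-1$, which then anticommutes with every such $M$. For the right choice of sign, $\pm\det(e,\mathsf Je')$ is an inner product, and every $B(e,\cdot)$ is symmetric for it. Since $B$ is itself symmetric, Assumption~\ref{ass} holds.
\end{proof}

\section{Proof of Lemma~\ref{lem:window}}\label{sec:window}

We rescale by $h\mapsto h(\Lambda^{-2}t,\Lambda^{-1}x)$. The window becomes $[0,1]$ and the period becomes $\Lambda$. The matrices $\sigma$ and $V$ are replaced by $\Lambda^{-1/2}\sigma$ and $\Lambda^{-1}V$, and slopes are divided by $\Lambda$. We keep the same names for the rescaled objects and use the normalised measure in $L^p$ norms. Thus $\|w_0\|_\infty\le1/K$ and $\|y_0\|_{C^{-\beta}}\le\Lambda^{-2/5}$. Write $G_t=e^{tD\p^2}$.

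The next statement is the small-data case of the standard local theory. We include the argument because we need it uniformly in the period.

\begin{prop}\label{prop:RS}
There are $\eps_0>0$ and a random variable $\cZ\ge1$, with $\EE\cZ^p\le C_p\Lambda$ for all $p$, such that the following holds. Let $f$ be a $\mathbb C^d$-valued distribution and let $z,z'\in\mathbb C$, with $\|f\|_{C^{-\beta}}+|z|\cZ+|z'|\le\eps_0$. For a suitable constant vector $c(z)$, polynomial in $z$, the equation
\[
\p_tv=D\p^2v+B(\p v+Gf,\p v+Gf)+z'V(\p v+Gf)+z\sigma\xi^N-c(z),\qquad v(0)=0,
\]
has a solution on $[0,1]$ with $\sup_t\|v(t)\|_{C^{1-\beta}}\lesssim1$. It depends holomorphically on $(f,z,z')$. The constants depend neither on $\Lambda$ nor on the mollification scale.
\end{prop}

\begin{proof}
Use the regularity structure of the KPZ equation with $|\Xi|=-\frac32-\kappa$ for some $\kappa<a$, with one integration operator for each diagonal entry of $D$. By the BPHZ theorem \cite{CH16,HS24}, the norm of the BPHZ model on a unit box has all moments bounded, uniformly in the period and the mollification. Here a noise mollified only in space is treated as a limit of noises that are also mollified in time. Let $\cZ$ be one plus the norm of the model on $[-1,2]\times\R$. There are $O(\Lambda)$ boxes, so $\EE\cZ^p\le C_p\Lambda$.

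Multiplying each tree with $k$ noises by $\cZ^{-k}$ gives an admissible model of bounded norm. For this model, consider the fixed-point problem
\[
\mathcal V=\mathcal P\mathbf 1_+\big[B(\mathcal U,\mathcal U)+z'V\mathcal U+z\cZ\sigma\Xi\big],\qquad\mathcal U=\p\mathcal V+\mathcal Gf,
\]
in $\cD^{\gamma,\eta}$, with $\gamma=\frac32+2\kappa$ and $\eta=1-\beta$. Here $\mathcal P$ is the abstract heat convolution and $\mathcal Gf$ is the Taylor lift of $Gf$. We have $\mathcal U\in\cD^{\gamma-1,-\beta}$ and $B(\mathcal U,\mathcal U)\in\cD^{\kappa,-2\beta}$, and $-2\beta>\eta-2$.

By the estimates for products, derivatives and integration in \cite[Sections 6 and 7]{Hai14}, the right-hand side is a bounded polynomial of degree two in $(\mathcal V,f,z\cZ,z')$. These estimates are local and in supremum norms, so their constants do not depend on the period. For small $\eps_0$ the map is a contraction on a small ball. Its iterates are polynomials that converge uniformly, so the fixed point is holomorphic.

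By \cite{BCCH}, its reconstruction solves the stated equation. The counterterm is constant, because terms proportional to the slope come from trees that are odd under spatial reflection. The bound in $C^{1-\beta}$ follows from the bound in $\cD^{\gamma,\eta}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Apply Proposition~\ref{prop:RS} with
\[
f=w_0+\alpha y_0,\qquad z=\alpha\Lambda^{-1/2},\qquad z'=\alpha^2\Lambda^{-1},
\]
for a complex parameter $\alpha$. The event $\{\cZ\le\Lambda^{1/10}\}$ has probability $1-O(\Lambda^{-10})$. On it, and for large $K$, this choice is allowed for all $|\alpha|\le c\Lambda^{2/5}$. At $\alpha=1$ we have $u=\p v+Gf$, which gives the last bound in \eqref{eq:Hprime}.

Write $v=\sum_k\alpha^kv_k$. Cauchy's estimate gives $\|v_k(1)\|_{C^{1-\beta}}\lesssim(c\Lambda^{2/5})^{-k}$. Differentiating the equation in $\alpha$ shows that $\p v_0+Gw_0=\bar w$ and that $\p v_1+Gy_0=\Lambda^{-1/2}(y^0+I)$, where
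\[
y^0(t)=\Lambda^{1/2}P(t,0)y_0,\qquad I(t)=\int_0^t\p Q(t,r)\sigma\,dW_r .
\]
Let $X$ be defined like $I$ with $A=0$. The expectation $\EE B(X,X)$ is constant in space, and $Q$ preserves constants. Hence $v_2(1)$ differs by a constant from
\[
H=\Lambda^{-1}\int_0^1Q(1,t)\Big(B(y^0+I,y^0+I)-\EE B(X,X)+V\bar w\Big)dt .
\]
Let $H'$ be the mean-zero function for which the identity in Lemma~\ref{lem:window} holds. On the event above, it differs by a constant from $\sum_{k\ge3}v_k(1)$. This proves \eqref{eq:Hprime}.

It remains to prove \eqref{eq:H}. We bound each term of $\Lambda H$ in $L^2(\Omega\times\T)$, using \eqref{eq:kernel}. Write $\mathsf y=[y_0]_\Lambda$, computed in the original variables. By \eqref{eq:smoothing}, $\|y^0(t)\|_4\lesssim t^{-\beta/2}\mathsf y$.

\smallskip\noindent\emph{Deterministic terms.} The term $V\bar w$ contributes $O(|V|)$. The term $B(y^0,y^0)$ contributes $O(\mathsf y^2)$, since $\beta<1$.

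\smallskip\noindent\emph{Fluctuations.} The mollifier is a contraction on $L^2$, so it can be dropped when estimating norms in Wiener chaos. For $t\le t'$, the covariance of $I$ is then bounded by a constant times
\[
|\sigma|^2\int_0^t\frac{p_{t+t'-2r}(x-x')}{(t-r)^{1/2}(t'-r)^{1/2}}\,dr\lesssim\frac{|\sigma|^2}{|t-t'|^{1/2}+|x-x'|}.
\]
The term $B(y^0,I)$ therefore has mean square at most a constant times
\[
|\sigma|^2\mathsf y^2\iint(tt')^{-\beta/2}|t-t'|^{-1/2}\,dt\,dt'\lesssim|\sigma|^2\mathsf y^2 .
\]
The square of the covariance is $O(|\sigma|^4|t-t'|^{-3/4}|x-x'|^{-1/2})$. We integrate this against $p_{1-t}$ and $p_{1-t'}$. The component of $B(I,I)$ in the second chaos then has mean square at most a constant times
\[
|\sigma|^4\iint|t-t'|^{-3/4}(2-t-t')^{-1/4}\,dt\,dt'\lesssim|\sigma|^4 .
\]

\smallskip\noindent\emph{The mean.} We claim that $|\EE B(I,I)-\EE B(X,X)|\lesssim|\sigma|^2$ pointwise. Split the Duhamel series as $\p Q=k_0+k_1+k_2$. Here $k_0=\p G$, the kernel $k_1$ is linear in $A$, and $k_2$ is the rest. Then
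\[
|k_i(t,r)|\lesssim(t-r)^{(i-1)/2}p_{t-r}.
\]
Since $\int p_t^2\,dx\lesssim t^{-1/2}$, every pairing of $k_i$ with $k_j$ for $i+j\ge2$ is $O(|\sigma|^2)$. The pairing of $k_0$ with itself is $\EE B(X,X)$. The pairing of $k_0$ with $k_1$ is a sum, over components, of terms
\[
\int_0^t\!\!\int\p G_{t-r}(x-x')\,A(r,x')\,\mathfrak c_{t,r}(x-x')\,dx'\,dr,
\]
where $\mathfrak c_{t,r}(x-x')=\EE[X(t,x)\otimes X(r,x')]$. The function $\mathfrak c_{t,r}$ is even and is $O(|\sigma|^2(t-r)^{-1/2})$. Since $\p G$ is odd, we may replace $A(r,x')$ by $A(r,x')-A(r,x)$. By \eqref{eq:det1}, this difference is $O(r^{-1/2}|x-x'|)$. The integral is therefore bounded by a constant times
\[
|\sigma|^2\int_0^tr^{-1/2}(t-r)^{-1/2}\,dr=\pi|\sigma|^2 .
\]
This proves the claim, and with it \eqref{eq:H}.
\end{proof}

\begin{thebibliography}{BCCH21}

\bibitem[BC24]{BC24} B.~Bringmann and S.~Cao. Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions. arXiv:2403.16878.

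\bibitem[BCCH21]{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev and M.~Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[BG97]{BG97} L.~Bertini and G.~Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997).

\bibitem[Bou98]{Bou98} J.~Bourgain. Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity. \emph{Int. Math. Res. Not.} (1998).

\bibitem[CH16]{CH16} A.~Chandra and M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

\bibitem[EK92]{EK92} D.~Erta\c s and M.~Kardar. Dynamic roughening of directed lines. \emph{Phys. Rev. Lett.} 69 (1992).

\bibitem[ES26]{ES26} S.~Esquivel and F.~Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.

\bibitem[FH17]{FH17} T.~Funaki and M.~Hoshino. A coupled KPZ equation, its two types of approximations and existence of global solutions. \emph{J. Funct. Anal.} 273 (2017).

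\bibitem[GP17]{GP17} M.~Gubinelli and N.~Perkowski. KPZ reloaded. \emph{Comm. Math. Phys.} 349 (2017).

\bibitem[Hai14]{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem[HM18]{HM18} M.~Hairer and J.~Mattingly. The strong Feller property for singular stochastic PDEs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

\bibitem[HR24]{HR24} M.~Hairer and T.~Rosati. Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise. \emph{Ann. PDE} 10 (2024).

\bibitem[HS24]{HS24} M.~Hairer and R.~Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem[HZ24]{HZ24} M.~Hairer and W.~Zhao. Ergodicity of 2D singular stochastic Navier--Stokes equations. arXiv:2411.03482.

\bibitem[KM17]{KM17} A.~Kupiainen and M.~Marcozzi. Renormalization of generalized KPZ equation. \emph{J. Stat. Phys.} 166 (2017).

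\bibitem[P\v S08]{PS08} P.~Pol\'a\v cik and V.~\v Sver\'ak. Zeros of complex caloric functions and singularities of complex viscous Burgers equation. \emph{J. Reine Angew. Math.} 616 (2008).

\bibitem[Spo14]{Spo14} H.~Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. \emph{J. Stat. Phys.} 154 (2014).

\bibitem[SS26]{SS26} J.~Sauer and R.~Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.

\bibitem[Str67]{Str67} G.~Strang. On strong hyperbolicity. \emph{J. Math. Kyoto Univ.} 6 (1967).

\bibitem[ZZZ22]{ZZZ22} X.~Zhang, R.~Zhu and X.~Zhu. Singular HJB equations with applications to KPZ on the real line. \emph{Probab. Theory Related Fields} 183 (2022).

\end{thebibliography}

\end{document}
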